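\documentclass[11pt,reqno]{amsproc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Arg}{Arg}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\im}{Im}
\def\eps{\varepsilon}
\def\e{{\rm e}}
\def\dd{{\rm d}}
\def\de{\partial}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

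\title[Filamentation near convex shear flows]{Filamentation in the Euler equations near the Poiseuille flow and other convex shear flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the 2d Euler equations in a periodic channel and ask which solutions avoid the creation of small scales. Our first result has no smallness assumption. For an explicit class of monotone convex shear flows, every other solution in the same isovortical class forms vorticity filaments whose number grows at least linearly in time.

Our second result covers all shear flows with nonvanishing curvature, including the Poiseuille flow. Every solution that starts in a suitable neighborhood, of finite regularity, is either a stationary shear or forms filaments at a linear rate. In the second case the $L^1$ norm of the vorticity gradient grows at least linearly, and the vorticity has no uniform limit along any sequence of times tending to infinity. Hence near these flows the loss of smoothness conjectured by Yudovich occurs for all nonstationary data, and there are no periodic or quasi-periodic solutions besides the shears. The proofs rest on an exact nonlinear form of the cross term in the hypocoercivity functional of Coti Zelati, Elgindi and Widmayer.
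\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $D=\T\times[-1,1]$, with $\T=\R/2\pi\Z$. The velocity $\uu=(u,v)$ and the pressure $\Pi$ of an ideal fluid in $D$ obey the Euler equations
\begin{equation}\label{eq:euler}
\de_t\uu+(\uu\cdot\nabla)\uu+\nabla\Pi=0,\qquad \nabla\cdot\uu=0,\qquad v|_{y=\pm1}=0.
\end{equation}
We take the vorticity with the sign $\Omega=\de_yu-\de_xv$, so that
\begin{equation}\label{eq:vort}
\de_t\Omega+\uu\cdot\nabla\Omega=0,\qquad \uu=(\de_y\Psi,-\de_x\Psi),\qquad \Delta\Psi=\Omega .
\end{equation}
Data with vorticity $\Omega^{in}\in C^1(D)$ give rise to unique global classical solutions. The vorticity determines the velocity up to a horizontal constant, which affects none of our statements.

Every shear flow $(V(y),0)$ is stationary, with vorticity $V'$. If $V''$ does not vanish, as for the \emph{Poiseuille flow} $V=y^2$, the shear is Lyapunov stable in the $L^2$ norm of the vorticity \cite{Arnold}. In stronger norms the opposite is expected. Yudovich conjectured that the vorticity gradient grows without bound for a large set of data \cite{Yudovich,MSY}, and \v Sver\'ak that generic orbits are not precompact \cite{Sverak}; see the survey \cite{DE}. Such conjectures have to allow for exceptions, because the Euler equations have many steady, periodic and quasi-periodic solutions \cite{CF,BHM}. The problem we address is to find the exceptions near a stable shear flow: which solutions retain their smoothness, or at least their modulus of continuity, for all time? We show that near a convex shear flow only the shear flows do.

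We measure small scales by counting filaments. For $\eps>0$, let $n_\eps(t,x)$ be the largest integer $n$ for which there are points $y_1<y_1'\le y_2<\dots\le y_n<y_n'$ with
\begin{equation}\label{eq:count}
\Omega(t,x,y_i)-\Omega(t,x,y_i')\ge\eps\quad(1\le i\le n),\qquad\text{and set}\qquad N_\eps(t)=\frac1{2\pi}\int_\T n_\eps(t,x)\,\dd x .
\end{equation}
We say that a solution \emph{filaments} if there are $\eps,c>0$ such that $N_\eps(t)\ge c|t|$ for all large $|t|$. At each such time $\Omega$ changes by $\eps$ between two points at distance at most $2/(c|t|)$. Moreover, for some $c'>0$,
\begin{equation}\label{eq:growth}
\|\nabla\Omega(t)\|_{L^1}\ge c'|t|,\qquad \|\Omega(t)\|_{C^\alpha}\ge c'|t|^\alpha\quad(0<\alpha\le1).
\end{equation}
In particular, no sequence $\Omega(t_k)$ with $|t_k|\to\infty$ is equicontinuous.

There are two results. Section \ref{sec:large} treats data of any size, and Section \ref{sec:small} treats small perturbations of an arbitrary convex shear flow.

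\subsection{Data of arbitrary size}
The first theorem describes entire isovortical classes.

\begin{theorem}\label{thm:large}
Let $V\in C^2([-1,1])$ satisfy $V''>0$ and
\begin{equation}\label{eq:pinch}
\max V''-\min V''\le\tfrac25\min V'.
\end{equation}
Let $\phi=(\phi_1,\phi_2)$ be any area-preserving $C^1$ diffeomorphism of $D$ that maps each wall to itself, and let $\Omega^{in}=V'\circ\phi_2$. Then either $\Omega^{in}=V'(y)$, or the solution filaments.
\end{theorem}

Condition \eqref{eq:pinch} holds for convex profiles close to the Couette flow. It also holds for $V=(1+y)^2+ay$ with any $a\ge0$, where $a=0$ is one half of the Poiseuille flow. In each of these classes the shear flow is the only orbit that is precompact in $C^0$.

The idea comes from the work of Coti Zelati, Elgindi and Widmayer \cite{CZEW} on enhanced dissipation near the Poiseuille flow on $\T\times\R$. They observed that the nonlocal part of the linearized equation contributes with a favorable sign to the cross term of hypocoercivity. Without viscosity, their identity \cite[Lemma 2.4]{CZEW} for the perturbation $\omega=\Delta\psi$ reads
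\begin{equation}\label{eq:CZEW}
\frac{\dd}{\dd t}\int y\,\de_x\omega\,\de_y\omega=-2\|y\de_x\omega\|_{L^2}^2-4\|\de_{xy}\psi\|_{L^2}^2 .
\end{equation}
They compare the right-hand side with a second quadratic quantity, in which the nonlocal terms cancel.

Used perturbatively, \eqref{eq:CZEW} says nothing once $\nabla\omega$ has become large. We replace the cross term by a weighted average of the angle through which pairs of particles turn around each other. Its derivative can be computed exactly, contains no derivative of $\Omega$, and has the quadratic form of \eqref{eq:CZEW} as its leading part (Remark \ref{rem:link}). The angle itself is bounded by the number of filaments. Averaged turning angles go back to the description of the Calabi invariant by Fathi \cite{Fathi} and Gambaudo and Ghys \cite{GG}.

The conserved quantities are collected in Section \ref{ssec:cons}, the angles are defined in Section \ref{ssec:wind}, and the identity is derived in Section \ref{ssec:cross}. Theorem \ref{thm:large} follows in Section \ref{ssec:prooflarge}.

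\subsection{Perturbations of convex shear flows}
The second theorem requires neither \eqref{eq:pinch} nor monotonicity of the velocity. We write $\av{g}$ for the average of $g$ in $x$, and $\|\cdot\|$ for the norm of $L^2(D,\dd x\dd y/2\pi)$.

\begin{theorem}\label{thm:small}
For every $\Lambda\ge1$ there is $\eta_0>0$ with the following property. If
\begin{equation}\label{eq:hyp}
\de_y\Omega^{in}\ge\Lambda^{-1},\qquad \|\Omega^{in}\|_{C^{60}}\le\Lambda,\qquad 0<\eta:=\|\Omega^{in}-\av{\Omega^{in}}\|\le\eta_0,
\end{equation}
then
\begin{equation}\label{eq:main}
N_{\eta^5}(t)\ge\eta^3|t|\qquad\text{for all }|t|\ge\eta^{-3}.
\end{equation}
If $|\Omega^{in}|\ge\Lambda^{-1}$ on $D$, then $C^{60}$ may be replaced by $C^1$ in \eqref{eq:hyp}.
\end{theorem}

Together with \eqref{eq:growth}, and a reflection in $x$ when $V''<0$, this classifies the exceptional solutions.

\begin{corollary}\label{cor}
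Let $V$ be smooth, with $V''\ne0$ on $[-1,1]$. There is a $C^{60}$ neighborhood of $V'$ such that, for every $\Omega^{in}$ in it, the following are equivalent:
\begin{enumerate}
\item the solution is a stationary shear flow;
\item $\Omega(t_k)$ converges uniformly for some sequence with $|t_k|\to\infty$;
\item $\liminf_{|t|\to\infty}|t|^{-1}\|\nabla\Omega(t)\|_{L^1}=0$.
\end{enumerate}
If also $V'\ne0$ on $[-1,1]$, the same holds in a $C^1$ neighborhood.
\end{corollary}

Earlier results on growth are of three kinds. The first needs a special feature of the data. This can be a nonconstant vorticity along a wall \cite{Yudovich,Nadirashvili,MSY}, or a hyperbolic point held in place by a symmetry \cite{Denisov,KS}. The rate can then be much faster than linear.

The second kind holds for generic data. After the instability theorem of Koch \cite{Koch}, Drivas, Elgindi and Jeong \cite{DEJ} proved unbounded growth of H\"older norms for a residual set of data near stable steady states with shear. Alazard and Said \cite{AS} obtained loss of regularity for a residual set of smooth data. The paper \cite{DEJ} is the closest to ours, and we owe to it the idea that the winding of particles can be followed for all time using only $L^2$ stability. A category argument, however, does not decide the fate of a given datum, and it leaves room for large families of quasi-periodic solutions.

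The third kind is nonlinear inviscid damping \cite{BM,IJ,MZ}. It gives a much finer description of the solution, for Gevrey perturbations of monotone flows.

On the side of rigidity, steady flows in the channel without stagnation points are shears \cite{HN}. So are traveling waves whose vorticity is close to that of the Poiseuille flow in $H^s$, $s>5$ \cite{CZEW2}. Such rigidity fails below $H^{3/2}$ \cite{LZ,CL}. To our knowledge, Corollary \ref{cor} is the first result in finite regularity that gives infinite growth for every nonstationary solution near a steady state. It also shows loss of the modulus of continuity, and its lower bounds hold at all large times.

The new difficulty in Theorem \ref{thm:small} is the critical point of the profile. The shear has opposite signs on its two sides, so fluid that crosses it can undo the average winding. After the basic bounds of Section \ref{ssec:setup}, we show in Section \ref{ssec:coerc} that this is the only obstruction to coercivity. In Section \ref{ssec:transport} we prove that such transport creates filaments by itself. The two estimates are combined in Section \ref{ssec:proofsmall}.

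\begin{remark}
\v Sver\'ak's conjecture concerns compactness in $L^2$. We prove loss of compactness in $C^0$ only, and we do not prove inviscid damping. The exponents in \eqref{eq:hyp} and \eqref{eq:main} have not been optimized. The $C^{60}$ bound is used once, in Lemma \ref{lem:lower}, to keep the initial perturbation from concentrating in a thin strip.
\end{remark}

\section{Data of arbitrary size}\label{sec:large}
Here we derive the identity on which both theorems rest, and prove Theorem \ref{thm:large}. We assume throughout that
\begin{equation}\label{eq:standing}
\Omega^{in}=\Omega^\sharp\circ\phi,\qquad \Omega^\sharp\in C^1(D),\qquad \de_y\Omega^\sharp\ge\Lambda^{-1},\qquad |\Omega^\sharp|\le\Lambda,
\end{equation}
with $\phi$ as in Theorem \ref{thm:large}. In Theorem \ref{thm:small}, $\phi$ is the identity. Since $\Omega(-t,-x,y)$ is again a solution, it is enough to consider $t\ge0$.

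\subsection*{Notation conventions for Section \ref{sec:large}}
An integral without a domain is taken over $D$ with respect to $\dd x\dd y/2\pi$. We write $|E|$ for the corresponding measure of a set, so that $|D|=2$. The constants $c,C$ and those implied by $\lesssim$ depend only on $\Lambda$. Points of the plane are identified with complex numbers, and $\Arg$ takes values in $(-\pi,\pi]$.

\subsection{Conserved quantities}\label{ssec:cons}
The function $\Sigma(\lambda)=-1+|\{\Omega(t)<\lambda\}|$ does not depend on $t$. By \eqref{eq:standing} it is $\Lambda$-Lipschitz, and it maps the range of $\Omega$ bijectively onto $[-1,1]$. Define a profile $U$ by
\[
U'=\Sigma^{-1},\qquad U(-1)=\av{u}(t,-1).
\]
The last quantity is constant by Kelvin's theorem. We have
\begin{equation}\label{eq:convex}
|U'|\le\Lambda,\qquad U'(z)-U'(z')\ge\Lambda^{-1}(z-z')\quad\text{for }z\ge z'.
\end{equation}
By a Galilean transformation we arrange that $\min U=0$. We normalize $\Psi=0$ on the lower wall, so that $\Psi=\int u$ on the upper wall.

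The \emph{label} $S=\Sigma(\Omega)$ is transported by the flow and satisfies $\Omega=U'(S)$. It is uniformly distributed on $[-1,1]$, that is,
\begin{equation}\label{eq:equi}
\int g(S)=\int g(y)\qquad\text{for all }g\in C([-1,1]).
\end{equation}
We measure the deviation from the shear flow $U$ by
\[
h=y-S,\qquad \delta=U(y)-U(S),\qquad \psi=\Psi-\int_{-1}^yU(z)\,\dd z,\qquad \omega=\Delta\psi=U'(S)-U'(y),
\]
and we put $P=\av{\psi_y}=\av u-U$. Then $\de_yP=\av\omega$ and $P(t,\pm1)=0$. The function $\psi-\av\psi$ also vanishes on the walls. Elliptic regularity therefore gives
\begin{equation}\label{eq:elliptic}
\|\nabla\psi\|_{L^\infty}\lesssim\|\omega\|_{L^{7/3}},\qquad \|\uu\|_{L^\infty}\lesssim1,\qquad |\uu(z)-\uu(z')|\lesssim d(z,z')L(z,z').
\end{equation}
Here $d$ is the distance on $D$ and $L=\log(2+1/d)$.

The next lemma is a classical form of Arnold's stability argument \cite{Arnold,MS}. The function $P$ is the wave activity of \cite{NZ}.

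\begin{lemma}\label{lem:cons}
For $s\in[-1,1]$ and $g\in C([-1,1])$ we have
\begin{gather}
P(t,s)=\int_{\{y<s\}\triangle\{S<s\}}|\Omega-U'(s)|\ \ge0,\label{eq:P}\\
\int g(y)\psi_y=\int_{-1}^1gP\,\dd y=-\int\Omega\int_S^yg(z)\,\dd z=\int\!\int_S^y\big(U'(z)-\Omega\big)g(z)\,\dd z.\label{eq:gP}
\end{gather}
The quantities
\[
\cP=\int_{-1}^1P\,\dd y,\qquad \cE=\frac12\|\nabla\psi\|^2+\int_{-1}^1UP\,\dd y
\]
are constant in time, and
\begin{equation}\label{eq:Ph}
(2\Lambda)^{-1}\|h\|^2\le\cP\le\|h\|\|\omega\|.
\end{equation}
\end{lemma}

\begin{proof}
We have $P(t,s)=\int_{\{y<s\}}\Omega-\int_{\{S<s\}}\Omega$. The two sets have the same measure, so $\Omega$ may be replaced by $\Omega-U'(s)$, which has the sign of $S-s$. This gives \eqref{eq:P}.

Let $G'=g$. By an integration by parts and \eqref{eq:equi},
\[
\int_{-1}^1gP\,\dd y=-\int G(y)\omega=\int\big(G(S)-G(y)\big)\Omega .
\]
Also $\int\!\int_S^yU'g\,\dd z=0$ by \eqref{eq:equi}, and \eqref{eq:gP} follows.

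Since $\cP=\int(u-U)$ and $\cE=\frac12\int(|\uu|^2-U^2)$, these are conserved along with momentum and energy. Finally, \eqref{eq:Ph} follows from \eqref{eq:convex} and \eqref{eq:gP} with $g=1$.
\end{proof}

\subsection{Winding numbers}\label{ssec:wind}
Let $\Phi_t$ be the flow map. We name particles by their initial positions $p\in[0,2\pi)\times(-1,1)$, and write $Z_p=X_p+iY_p$ for the trajectory of $p$ lifted to the strip $\R\times[-1,1]$. A subscript $p$ means evaluation along this trajectory. Thus $S_p$ and $\Omega_p$ are constant.

Fix two particles with $S_p<S_q$. Consider the vertical segments from $\phi(q)$ to the upper wall and from $\phi(p)$ to the lower wall, and map them by $\Phi_t\circ\phi^{-1}$. By \eqref{eq:standing}, we obtain an arc from $\Phi_t(q)$ to the upper wall on which $\Omega\ge\Omega_q$, and an arc $\gamma$ from the lower wall to $\Phi_t(p)$ on which $\Omega\le\Omega_p$.

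For $n\in\Z$, let $R_n$ be the lift of the first arc that starts at $Z_q+2\pi n$. The complement of $R_n$ in the strip is simply connected, and it contains the lower wall and the set $\{\Omega<\Omega_q\}$. On this complement there is a unique continuous branch $\vartheta_n(t,z)$ of $\arg\big(i(z-Z_q-2\pi n)\big)$ that agrees with $\Arg$ on the lower wall. Define integers $w_n(t,z)$ by
\begin{equation}\label{eq:w}
\vartheta_n(t,z)=\Arg\big(i(z-Z_q-2\pi n)\big)-2\pi w_n(t,z),\qquad\text{and set}\qquad w_n(t)=w_n(t,Z_p(t)).
\end{equation}
After pulling back by the flow, the domain of $\vartheta_n$ does not depend on $t$. Hence $\vartheta_n(t,Z_p(t))$ is continuous in $t$, by homotopy lifting.

It follows that $w_n(t)$ changes only at a \emph{crossing}, by which we mean a time when $X_p-X_q=2\pi n$ and $Y_p>Y_q$. It increases by one if $u_p>u_q$ at that time (a \emph{positive} crossing), and decreases by one if $u_p<u_q$ (a \emph{negative} crossing). In other words, $w=(w_n)_{n\in\Z}$ records how $p$ has passed on the wrong side of each periodic copy of $q$. We write $|w|_1=\sum_n|w_n|$.

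\begin{lemma}\label{lem:top}
If $\Omega_q-\Omega_p\ge\eps$, then $|w(t)|_1\le n_\eps(t,X_q(t))$. Consequently
\begin{equation}\label{eq:top}
\iint_{\Omega_q-\Omega_p\ge\eps}|w(t)|_1\,\dd p\,\dd q\le4N_\eps(t).
\end{equation}
\end{lemma}

\begin{proof}
Let $\Gamma\subset D$ be the vertical segment from $\Phi_t(q)$ to the upper wall. Let $\Gamma_1,\dots,\Gamma_k$ be those components of $\Gamma\cap\{\Omega<\Omega_q\}$ that meet $\{\Omega\le\Omega_p\}$. At the lower endpoint of each of them $\Omega=\Omega_q$. Therefore $k\le n_\eps(t,X_q)$.

Follow $\gamma$ until it first meets $\Gamma$, say in $\Gamma_i$. Replace the part of $\gamma$ between this point and its last visit to $\Gamma_i$ by a segment of $\Gamma_i$, and repeat with the rest of $\gamma$. The new path lies in $\{\Omega<\Omega_q\}$ and meets $\Gamma$ during at most $k$ parameter intervals. Lift it so that it ends at $Z_p$. The lift avoids every $R_n$, and all the $w_n(t,\cdot)$ vanish at its initial point. They are locally constant away from the lifts of $\Gamma$. Across each of the parameter intervals at most one of them changes, and by at most one. Hence $|w(t)|_1\le k$.

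Since $\Phi_t$ preserves area, \eqref{eq:top} follows by integration.
\end{proof}

\subsection{The nonlinear cross term}\label{ssec:cross}
The function $\Arg(1-\e^{-iz})$ jumps exactly on the rays $2\pi n+i\R_+$, and in the same way as $\Arg(i(z-2\pi n))$. Therefore
\[
\Theta(t)=\Arg\big(1-\e^{-i(Z_p-Z_q)}\big)-2\pi\sum_nw_n(t)
\]
is a branch of the argument of $1-\e^{-i(Z_p-Z_q)}$ that is continuous in time. Its derivative is
\begin{equation}\label{eq:Theta}
\dot\Theta=\sigma(p,q)+\frac12(u_q-u_p),\qquad \sigma(p,q)=\frac12\im\Big[(\dot Z_p-\dot Z_q)\cot\frac{Z_p-Z_q}2\Big].
\end{equation}
By \eqref{eq:elliptic}, uniformly in $t$ and $n$,
\begin{equation}\label{eq:log}
|\dot\Theta|+\Big|\frac{\dd}{\dd t}\vartheta_n(t,Z_p)\Big|\lesssim L(Z_p,Z_q).
\end{equation}

\begin{proposition}\label{prop:cross}
For $f\in C([-1,1])$ set
\[
\cD_f(t)=\int f(S)\big[hu-\Psi+J(S)\big],\qquad\text{where}\quad J(s)=\int_{\{S<s\}}u .
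\]
Then
\begin{equation}\label{eq:identity}
\iint_{S_p<S_q}\big(f(S_p)+f(S_q)\big)\,\dot\Theta\,\dd p\,\dd q=-\cD_f(t).
\end{equation}
Moreover, for all $T,\eps>0$,
\begin{equation}\label{eq:virial}
\int_0^T\cD_f\,\dd t\lesssim\|f\|_{L^\infty}\big(1+N_\eps(0)+N_\eps(T)+\eps^{1/2}T\big).
\end{equation}
\end{proposition}

\begin{proof}
Since $\sigma$ is symmetric, the left-hand side of \eqref{eq:identity} equals
\[
\int f(S_p)\int\Big[\sigma(p,q)+\frac12\sgn(S_q-S_p)(u_q-u_p)\Big]\dd q\,\dd p .
\]
We compute the inner integral in the variable $z=Z_q$.

The horizontal average of $\cot\frac{Z_p-z}2$ is $-i\sgn(Y_p-y)$. So the part of $\sigma$ that contains $\dot Z_p$ contributes $-Y_pu_p$.

Let $G(z)=\log|\sin\frac{z-Z_p}2|$. By the Cauchy--Riemann equations, the part of $\sigma$ that contains $\dot Z_q$ is $-uG_y+vG_x=-\nabla\Psi\cdot\nabla G$. The Laplacian of $G$ is a Dirac mass of weight $2\pi$ at $Z_p$, and the outward flux of $\nabla G$ through each wall is $\pi$. With our normalization of the measure, this part contributes $\Psi_p-\frac12\int u$.

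Finally, since $S$ is uniformly distributed,
\[
\frac12\int\sgn(S_q-S_p)(u_q-u_p)\,\dd q=\frac12\int u-J(S_p)+S_pu_p .
\]
The three contributions add up to $-[h_pu_p-\Psi_p+J(S_p)]$, which proves \eqref{eq:identity}.

Now integrate \eqref{eq:identity} over $[0,T]$. Fubini's theorem applies by \eqref{eq:log}. For the pairs with $\Omega_q-\Omega_p\ge\eps$ we use $|\Theta|\le\pi+2\pi|w|_1$ and \eqref{eq:top} at the times $0$ and $T$. The remaining pairs form a set of measure $O(\eps)$, because $\Sigma$ is Lipschitz. Since $L\in L^2(D\times D)$, they contribute $O(\|f\|_{L^\infty}\eps^{1/2}T)$.
\end{proof}

We will use two weights. To write the resulting formulas, set
\[
I=\int_S^y(z-S)U'(z)\,\dd z=hU(y)-\int_S^yU(z)\,\dd z .
\]
Whatever the sign of $h$, the first integral is taken against a positive measure of mass $h^2/2$.

\begin{lemma}\label{lem:D}
We have
\begin{align}
\cD_1&=2\int(I+h\psi_y),\label{eq:D1}\\
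\cD_{U'}&=\|v\|^2+\frac12\|\psi_y+\delta\|^2+\int\Big(\frac12\psi_y^2+\Omega h\psi_y+\Omega I\Big).\label{eq:DU}
\end{align}
\end{lemma}

\begin{proof}
By Fubini's theorem, $\int f(S)J(S)=\int u\int_S^1f(z)\,\dd z$. Also $\int\Psi=\int(1-y)u$. Hence $\cD_1=2\int hu$. Since $u=U(y)+\psi_y$, and $\int hU(y)=\int I$ by \eqref{eq:equi}, we obtain \eqref{eq:D1}.

For $f=U'$ we have $f(S)=\Omega$, and
\[
\int\Omega J(S)=\int u\big(U(1)-U(S)\big),\qquad -\int\Omega\Psi=\int|\uu|^2-U(1)\int u .
\]
As $u-U(S)=\psi_y+\delta$, this gives
\[
\cD_{U'}=\|v\|^2+\int\big(\psi_y+U(y)\big)\big(\psi_y+\delta+\Omega h\big).
\]
By \eqref{eq:equi}, $\int U(y)\delta=\frac12\|\delta\|^2$. By \eqref{eq:gP}, $\int U(y)(\psi_y+\Omega h)=\int\Omega I$. Collecting terms yields \eqref{eq:DU}.
\end{proof}

\begin{remark}\label{rem:link}
For $U=y^2$ we have $\omega=-2h$, and the quadratic part of \eqref{eq:DU} is $\|\psi_x\|^2+\|\psi_y-y\omega\|^2$. In the absence of walls this equals $\|y\omega\|^2+2\|\psi_y\|^2$. Up to a constant factor, that is the right-hand side of \eqref{eq:CZEW} for $\de_x^{-1}\omega$. Likewise, the quadratic parts of $4\cP$ and $4\cE$ are $\|\omega\|^2$ and $\|y\omega\|^2+2\|\nabla\psi\|^2$, the two monotone quantities of \cite{CZEW}. A different modification of the same cross term, by a bounded function of the generator of dilations, is used for the viscous problem in \cite{Zhang}.
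\end{remark}

\subsection{Proof of Theorem \ref{thm:large}}\label{ssec:prooflarge}
Here $U'=V'$. Put $a=\min V'$, $\lambda=\min V''$ and $b=\max V''$. Since $U'(z)\ge a+\lambda(1+z)$,
\begin{equation}\label{eq:Ilow}
I\ge h^2\Big[\frac a2+\frac\lambda6(1+S)+\frac\lambda3(1+y)\Big].
\end{equation}
We have $\omega=-\beta h$ for a function $\beta$ with values in $[\lambda,b]$. We split $h=-\omega/b+(1-\beta/b)h$.

For the first part, an integration by parts gives
\[
\int\omega\psi_y=\frac12\av{\psi_y^2}\Big|_{y=-1}^{y=1}\le\frac12\av{\psi_y^2}(1).
\]
The mean of $\psi_y(\cdot,1)$ is zero. For $k\ne0$ its $k$-th Fourier coefficient is $\int_{-1}^1\frac{\sinh k(1+y)}{\sinh2k}\,\widehat\omega_k(y)\,\dd y$, and the kernel is at most $(1+y)/2$ by convexity. By the Cauchy--Schwarz inequality, $\av{\psi_y^2}(1)\le\frac12\int(1+y)\omega^2$.

For the second part, the Poincar\'e inequality in $y$, applied to $P$ and to $\psi-\av\psi$, gives $\|\psi_y\|\le\frac2\pi\|\omega\|$. As $|\omega|\le b|h|$, we arrive at
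\[
\int h\psi_y\ge-\frac b4\int(1+y)h^2-\frac2\pi(b-\lambda)\|h\|^2\ge-\frac\lambda4\int(1+y)h^2-\Big(\frac12+\frac2\pi\Big)(b-\lambda)\|h\|^2 .
\]
By \eqref{eq:pinch}, $(\frac12+\frac2\pi)(b-\lambda)\le\frac a2$. Hence \eqref{eq:D1} and \eqref{eq:Ilow} imply
\[
\cD_1\ge\frac\lambda6\int(2+S+y)h^2\ge\frac\lambda6\int|h|^3\ge\frac{\lambda}{6\sqrt2}\|h\|^3\ge\frac{\lambda}{6\sqrt2}\Big(\frac{\cP}b\Big)^{3/2},
\]
where the last step uses \eqref{eq:Ph}.

If $\Omega^{in}$ is not $V'(y)$, then $h\not\equiv0$ at $t=0$, so $\cP>0$. Thus $\cD_1$ is bounded below by a positive constant for all time. We conclude by taking $f=1$ and $\eps$ small in \eqref{eq:virial}, noting that $N_\eps(0)$ is finite. \qed

\section{Perturbations of convex shear flows}\label{sec:small}
We turn to Theorem \ref{thm:small}, which we prove with the weight $f=U'$. Unless the $C^{60}$ bound is mentioned, we use only $\|\Omega^{in}\|_{C^1}\le\Lambda$ and the other two conditions in \eqref{eq:hyp}.

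\subsection*{Notation conventions for Section \ref{sec:small}}
We keep the conventions of Section \ref{sec:large}, and take $\eta_0$ as small as needed in terms of $\Lambda$. We set
\[
\ell=\eta^{1/7},\qquad \mu=\eta^{1/30},\qquad \eps=\eta^5 .
\]
Note that $\ell/\mu^4\to0$ as $\eta\to0$. Since $\Omega^{in}$ increases in $y$, we have $N_\eps(0)=0$, and $w(0)=0$ by Lemma \ref{lem:top}.

\subsection{Basic setup}\label{ssec:setup}
Let $\widetilde\Omega=\Omega^{in}-\av{\Omega^{in}}$. This function is Lipschitz and has norm $\eta$, so $\|\widetilde\Omega\|_{L^\infty}\lesssim\eta^{1/2}$. Now $U'$ is the increasing rearrangement of $\Omega^{in}$, and $\av{\Omega^{in}}$ is its own increasing rearrangement. Rearrangement is a contraction in $L^2$ and in $L^\infty$. Hence $g_0=U'-\av{\Omega^{in}}$ satisfies
\begin{equation}\label{eq:g0}
\|g_0\|\le\eta,\qquad \|g_0\|_{L^\infty}\lesssim\eta^{1/2}.
\end{equation}

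Let $y_0\in[-1,1]$ be the point where $U$ attains its minimum value $0$. By \eqref{eq:convex},
\begin{equation}\label{eq:Ulow}
\sgn(y-y_0)\,U'(y)\ge\Lambda^{-1}|y-y_0|,\qquad U(y)\ge(2\Lambda)^{-1}(y-y_0)^2 .
\end{equation}
If $|y_0|<1$, then $U'(y_0)=0$, and \eqref{eq:g0} gives
\begin{equation}\label{eq:Uup}
|U'(y)|\lesssim|y-y_0|+\ell .
\end{equation}

\begin{lemma}\label{lem:upper}
For all $t$,
\begin{equation}\label{eq:upper}
\cP\lesssim\eta^2,\qquad \|h\|+\|\omega\|\lesssim\eta,\qquad \|\nabla\psi\|_{L^\infty}\lesssim\ell^6,\qquad |\{|h|>\ell\}|\lesssim\ell^{12}.
\end{equation}
\end{lemma}

\begin{proof}
At $t=0$ we have $\omega=\widetilde\Omega-g_0$ and $|h|\le\Lambda|\omega|$. So \eqref{eq:Ph} gives $\cP\lesssim\eta^2$, and then $\|h\|\lesssim\eta$ for all $t$. Since $|\omega|\le\Lambda|h|+|g_0(S)|+|g_0(y)|$, the bound on $\|\omega\|$ follows from \eqref{eq:equi} and \eqref{eq:g0}. As $\omega$ is bounded, $\|\omega\|_{L^{7/3}}\lesssim\eta^{6/7}=\ell^6$, and we apply \eqref{eq:elliptic}. The last bound is Chebyshev's inequality.
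\end{proof}

The conserved quantities are also bounded from below.

\begin{lemma}\label{lem:lower}
We have $\cP\gtrsim\eta^2$. If $\|\Omega^{in}\|_{C^{60}}\le\Lambda$, then $\cE\gtrsim\mu\eta^2$.
\end{lemma}

\begin{proof}
We work at $t=0$. Suppose that $\omega(x,s)>0$. Then $\Omega^{in}(x,y)-U'(s)\ge\omega(x,s)/2$ whenever $0<s-y<\omega(x,s)/(2\Lambda)$, and these points lie in the domain of integration in \eqref{eq:P}. The case $\omega(x,s)<0$ is symmetric. Hence
\begin{equation}\label{eq:Plow}
P(0,y)\gtrsim\big\langle|\omega|\min\{|\omega|,1-|y|\}\big\rangle .
\end{equation}

Fix $x,x'$, and let $g(y)=|\Omega^{in}(x,y)-\Omega^{in}(x',y)|=|\omega(x,y)-\omega(x',y)|$. This function is $2\Lambda$-Lipschitz. We claim that
\[
\int_{-1}^1g\min\{g,1-|y|\}\,\dd y\gtrsim\int_{-1}^1g^2\,\dd y .
\]
By symmetry it suffices to integrate over $[0,1]$. Where $1-y\ge g(1)/(4\Lambda)$ we have $g\le6\Lambda(1-y)$, so the integrands are comparable. On the remaining interval $g(1)/2\le g\le3g(1)/2$, so both integrals are comparable to $g(1)^3$. This proves the claim. Averaging in $x,x'$ and using \eqref{eq:Plow}, we get $\cP\gtrsim\eta^2$.

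Under the $C^{60}$ bound, interpolation gives
\[
\sup_y\av{\widetilde\Omega^2}\lesssim\|\widetilde\Omega\|\,\|\widetilde\Omega\|_{H^1}\lesssim\eta^{2-1/60}.
\]
Let $E$ be the set of those $y$ whose distance to $\{-1,y_0,1\}$ is at least $c\eta^{1/60}$. If $c$ is small, then $\int_E\av{\widetilde\Omega^2}\,\dd y\ge\eta^2/2$. On $E$ we have $|\omega|\le C\eta^{1/2}\le1-|y|$, so \eqref{eq:Plow} gives $P\gtrsim\av{\omega^2}\ge\av{\widetilde\Omega^2}$. Also $U\gtrsim\mu$ on $E$ by \eqref{eq:Ulow}. Since $UP\ge0$ everywhere, $\cE\gtrsim\mu\eta^2$.
\end{proof}

\subsection{Coercivity of the cross term}\label{ssec:coerc}
By \eqref{eq:Ulow} and \eqref{eq:Uup}, we can fix $K=K(\Lambda)\ge10$ such that, if $|y_0|<1$,
\begin{equation}\label{eq:K}
U(y)-U(y')\ge2\ell^2\qquad\text{whenever}\quad|y-y_0|\ge(K-2)\ell\ \text{ and }\ |y'-y_0|\le6\ell .
\end{equation}
The fluid that has gone across the critical line $y=y_0$ occupies the set $\cC(t)=\cC^+(t)\cup\cC^-(t)$, where
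\[
\cC^\pm(t)=\big\{\pm(y_0-S)>K\ell,\ \ \pm(y-y_0)>K\ell\big\}.
\]
This set is empty if $|y_0|=1$.

\begin{proposition}\label{prop:coerc}
Under either set of hypotheses of Theorem \ref{thm:small}, we have for all $t$
\[
\cD_{U'}(t)+C|\cC(t)|\ge c\mu^4\eta^2 .
\]
\end{proposition}

\begin{proof}
Define $m=m(t)\ge0$ by $m^2\eta^2=\|v\|^2+\|\psi_y+\delta\|^2$.

\emph{Step 1: the last term in \eqref{eq:DU}.} Denote its integrand by $r$. Since $|U'(z)-\Omega|\le|\omega|$ for $z$ between $S$ and $y$,
\[
r=\frac12(\psi_y+\Omega h)^2+\Omega\int_S^y(z-S)\big(U'(z)-\Omega\big)\dd z\ge-Ch^2|\omega| .
\]
Thus $r\ge-C$ everywhere, and $r\ge-C\ell|h||\omega|$ where $|h|\le\ell$.

Consider a point outside $\cC$ with $|h|>\ell$. We claim that $\Omega U'(z)\ge-C\ell$ for all $z$ between $S$ and $y$. If $y_0$ does not lie strictly between $S$ and $y$, the product is nonnegative. Otherwise $S$ or $y$ is within $K\ell$ of $y_0$. In the first case $|\Omega|\lesssim\ell$ by \eqref{eq:Uup}. In the second case the product is negative only for $z$ between $y_0$ and $y$, where $|U'(z)|\lesssim\ell$. This proves the claim, and so $\Omega I\ge-C\ell h^2$. Moreover $|\Omega h\psi_y|\lesssim\ell^6|h|\le\ell h^2$. Hence $r\ge-C\ell h^2$ at such a point.

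With \eqref{eq:upper}, these bounds give
\begin{equation}\label{eq:step1}
\cD_{U'}\ge\tfrac12m^2\eta^2-C\ell\eta^2-C|\cC| .
\end{equation}

\emph{Step 2: a lower bound for $m$.} Let $\tilde\psi=\psi-\av\psi$. It vanishes on the walls, and $\|\tilde\psi\|\le\|\psi_x\|=\|v\|$. Since $P\ge0$,
\[
\|\nabla\psi\|^2=-\int\omega\tilde\psi+\|P\|^2\le\|\omega\|\|v\|+\|P\|_{L^\infty}\cP\lesssim(m+\ell)\eta^2 .
\]
It follows that
\begin{equation}\label{eq:delta}
\|\delta\|\le\|\psi_y+\delta\|+\|\psi_y\|\lesssim(m+m^{1/2}+\ell^{1/2})\eta .
\end{equation}
We now show that
\begin{equation}\label{eq:mu}
\mu\lesssim m+m^{1/2}+\ell^{1/2}+\eta^{-2}|\cC| .
\end{equation}

If $|\Omega^{in}|\ge\Lambda^{-1}$, then $|h|\le\Lambda|\delta|$. Lemma \ref{lem:lower} and \eqref{eq:Ph} give $\eta^2\lesssim\cP\lesssim\eta\|\delta\|$, and \eqref{eq:mu} follows from \eqref{eq:delta}.

Suppose instead that the $C^{60}$ bound holds. Let $\rho=\max\{|S-y_0|,|y-y_0|\}$. Outside $\cC$ we have
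\[
\rho|h|\lesssim|\delta|+\ell|h| .
\]
Indeed, if $y_0$ is not strictly between $S$ and $y$, then $|\delta|\ge\rho|h|/(2\Lambda)$ by \eqref{eq:Ulow}. Otherwise $|h|\le2\rho$, and by \eqref{eq:Uup} the value of $U$ at the nearer of the two points is $O(\ell|h|)$. Its value at the farther point is then at most $|\delta|+C\ell|h|$, and it is at least $\rho^2/(2\Lambda)$.

Between $S$ and $y$ we have $0\le U\le\Lambda\rho$. So \eqref{eq:gP} with $g=U$ yields
\[
\int_{-1}^1UP\,\dd y\lesssim\int|\omega|\,\rho|h|\lesssim\eta\|\delta\|+\ell\eta^2+|\cC| .
\]
Adding $\frac12\|\nabla\psi\|^2$ and using $\cE\gtrsim\mu\eta^2$, we obtain \eqref{eq:mu} in this case too.

Since $\ell^{1/2}/\mu$ is small, \eqref{eq:mu} implies that $m\gtrsim\mu^2$ or $|\cC|\gtrsim\mu\eta^2$. In both cases $m^2\eta^2+|\cC|\gtrsim\mu^4\eta^2$. We conclude by \eqref{eq:step1}, because $\ell/\mu^4$ is small.
\end{proof}

\subsection{Transport across the critical line}\label{ssec:transport}
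It remains to control $|\cC|$. So far we have used only the sum $\sum_nw_n$, and we now use the individual $w_n$. Two particles with different velocities drift apart, so they keep meeting new periodic copies of each other. A positive crossing caused by an excursion of one particle can therefore be undone only by an excursion of the other at a nearby time. Excursions are rare, and such coincidences are much rarer.

\begin{proposition}\label{prop:transport}
For $T\ge\eta^{-3}$,
\[
\int_0^T|\cC(t)|\,\dd t\lesssim\ell^{-3}N_\eps(T)+\ell\eta^2T .
\]
\end{proposition}

\begin{proof}
The symmetry $\Omega(t,x,y)\mapsto-\Omega(t,x,-y)$ preserves the hypotheses and $N_\eps$, and it exchanges $\cC^+$ and $\cC^-$. So we treat only $\cC^+$. We may assume that $|y_0|<1-K\ell$, since otherwise this set is empty. We consider pairs of particles $(p,q)\in A\times A'$, where
\[
A=\{p:S_p<y_0-K\ell\},\qquad A'=\{q:y_0+3\ell<S_q<y_0+4\ell\}.
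\]
Then $|A'|=\ell$ and $\Omega_q-\Omega_p\ge\eps$.

\emph{Step 1: time blocks.} Divide $[0,T]$ into $M$ equal blocks $[t_{j-1},t_j]$ of length $\tau\in[4\pi\ell^{-2},8\pi\ell^{-2}]$. By \eqref{eq:upper}, a particle moves vertically by at most $\ell$ during a block. For any particle $p$, define the set of its excursions by
\[
G_p=\{1\le j\le M:|h_p(t_{j-1})|>\ell\}.
\]
For $p\in A$, let $B_p$ be the set of blocks during which $Y_p>y_0+K\ell$ at some time. Then $B_p\subset G_p$. By \eqref{eq:upper} and incompressibility,
\begin{equation}\label{eq:rare}
|\{p:j\in G_p\}|\lesssim\ell^{12}\quad\text{for each }j,\qquad \int_A\#B_p\,\dd p\ge\frac1\tau\int_0^T|\cC^+|\,\dd t .
\end{equation}

Let $d^j=w(t_j)-w(t_{j-1})$, so that $w(T)=\sum_jd^j$. If $n\in\supp d^j$, then $X_p-X_q=2\pi n$ at some time in block $j$. Hence $d^j$ has $O(\tau)$ nonzero entries, and \eqref{eq:w} and \eqref{eq:log} give
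\begin{equation}\label{eq:dj}
|d^j|_1\lesssim\tau\int_{t_{j-1}}^{t_j}L(Z_p,Z_q)\,\dd t .
\end{equation}
During a block $j\notin G_q$ we have $\ell<Y_q-y_0<6\ell$. By \eqref{eq:K} and the bound $|u-U(y)|\lesssim\ell^6$, the following hold.
\begin{itemize}
\item[(a)] If $j\notin G_p\cup G_q$, then $u_p-u_q\ge\ell^2$ throughout the block.
\item[(b)] If $j\in B_p\setminus G_q$, then $u_p-u_q\ge\ell^2$ and $Y_p>Y_q$ throughout the block. So the entries of $d^j$ are nonnegative, and they are not all zero because $\tau\ell^2\ge4\pi$.
\end{itemize}

\emph{Step 2: negative crossings in the blocks $j\notin G_q$.} Consider the $C^1$ map
\[
(t,x,y,y')\mapsto\big(\Phi_t^{-1}(x,y),\Phi_t^{-1}(x,y')\big),\qquad 0\le t\le T,\quad y>y'.
\]
The preimages of a pair $(p,q)$ correspond to its crossings. By incompressibility, the Jacobian has absolute value $|u(t,x,y)-u(t,x,y')|$. By the area formula, almost every pair has $u_p\ne u_q$ at all its crossings, and therefore has only finitely many.

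Let $e(p,q)$ be the number of negative crossings in blocks $j\notin G_q$. At such a crossing $Y_p>Y_q>y_0$. This forces $|h_p|>\ell$. It also gives $U(Y_p)>U(Y_q)$, so $0<u_q-u_p\lesssim\ell^6$. The area formula and \eqref{eq:upper} yield
\begin{equation}\label{eq:e}
\iint_{A\times A'}e(p,q)\,\dd p\,\dd q\lesssim T\ell^6\ell^{12}\lesssim M\ell^{16}.
\end{equation}

\emph{Step 3: cancellations in the blocks $j\in G_q$.} Suppose that $j\in B_p$ and $j'\in G_q$, and that $\supp d^j$ meets $\supp d^{j'}$. Then $X_p-X_q$ takes the same value at a time in block $j$ and at a time in block $j'$. Let $H$ be the interval of integers with endpoints $j$ and $j'$, and let $G=G_p\cup G_q$. Both endpoints belong to $G$. By (a) and the bound $|u|\lesssim1$,
\[
\ell^2\,\#(H\setminus G)\lesssim\#(H\cap G).
\]
So there is $c_1=c_1(\Lambda)\in(0,1)$ such that $G_p$ or $G_q$ has density at least $c_1\ell^2$ in $H$.

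For any particle $p$, let $G_p^*$ be the union of the intervals in $\{1,\dots,M\}$ in which $G_p$ has density at least $c_1\ell^2$. Then $G_p\subset G_p^*$. A minimal subcover by such intervals has overlap at most two, so $\#G_p^*\lesssim\ell^{-2}\#G_p$. By \eqref{eq:rare},
\begin{equation}\label{eq:star}
\int\#G_p^*\,\dd p\lesssim M\ell^{10}.
\end{equation}
In the situation above we have shown that $j\in G_q^*$ or $j'\in G_p^*$.

Let $F\subset\Z$ be the union of the sets $\supp d^j$ over $j\in B_p\setminus G_q^*$. We estimate $\sum_j\sum_{n\in F}d_n^j$ from below. Each $j\in B_p\setminus G_q^*$ contributes at least one, by (b). The other blocks outside $G_q$ contribute at least $-e(p,q)$ in total. The blocks in $G_q\setminus G_p^*$ contribute nothing, since their supports do not meet $F$. Therefore, for almost every pair,
\begin{equation}\label{eq:comb}
\#B_p\le|w(T)|_1+e(p,q)+\#(G_p\cap G_q^*)+\sum_{j\in G_p^*\cap G_q}|d^j|_1 .
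\end{equation}

\emph{Step 4: integration over pairs.} For the third term in \eqref{eq:comb} we integrate first in $p$. By \eqref{eq:rare} and \eqref{eq:star},
\[
\iint\#(G_p\cap G_q^*)\,\dd p\,\dd q\lesssim\ell^{12}\int\#G_q^*\,\dd q\lesssim M\ell^{22}.
\]
For the fourth term we integrate first in $q$. The integral of $L(z,\cdot)$ over a set of measure $O(\ell^{12})$ is $O(\ell^{12}|\log\ell|)$, hence $O(\ell^{11})$, uniformly in $z$. By \eqref{eq:rare}, \eqref{eq:dj} and \eqref{eq:star},
\[
\iint_{A\times A'}\sum_{j\in G_p^*\cap G_q}|d^j|_1\,\dd q\,\dd p\lesssim\tau^2\ell^{11}\int\#G_p^*\,\dd p\lesssim M\ell^{17}.
\]
We integrate \eqref{eq:comb} over $A\times A'$ and use \eqref{eq:top}, \eqref{eq:rare} and \eqref{eq:e}. This gives
\[
\frac\ell\tau\int_0^T|\cC^+|\,\dd t\lesssim N_\eps(T)+M\ell^{16}.
\]
Since $M\tau=T$ and $\ell^{15}=\ell\eta^2$, the proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:small}}\label{ssec:proofsmall}
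Let $T\ge\eta^{-3}$. We integrate the inequality of Proposition \ref{prop:coerc} over $[0,T]$, and apply \eqref{eq:virial} with $f=U'$ together with Proposition \ref{prop:transport}. As $N_\eps(0)=0$ and $\eps^{1/2}\le\ell\eta^2$, we find
\[
\mu^4\eta^2T\lesssim1+\ell^{-3}N_\eps(T)+\ell\eta^2T .
\]
For small $\eta_0$, the first and last terms on the right are absorbed by the left-hand side. Hence
\[
N_\eps(T)\gtrsim\ell^3\mu^4\eta^2T=\eta^{2+\frac37+\frac2{15}}\,T .
\]
The exponent is smaller than $3$, so \eqref{eq:main} holds after a last reduction of $\eta_0$. \qed

\begin{thebibliography}{99}

\bibitem{AS} T. Alazard and A. R. Said, \emph{Generic small-scale creation in the two-dimensional Euler equation}, preprint (2026).

\bibitem{Arnold} V. I. Arnold, \emph{On an a priori estimate in the theory of hydrodynamical stability}, Amer. Math. Soc. Transl. Ser. 2 \textbf{79} (1969).

\bibitem{BM} J. Bedrossian and N. Masmoudi, \emph{Inviscid damping and the asymptotic stability of planar shear flows in the 2D Euler equations}, Publ. Math. IH\'ES \textbf{122} (2015).

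\bibitem{BHM} M. Berti, Z. Hassainia and N. Masmoudi, \emph{Time quasi-periodic vortex patches of Euler equation in the plane}, Invent. Math. \textbf{233} (2023).

\bibitem{CL} \'A. Castro and D. Lear, \emph{Traveling waves near Poiseuille flow for the 2D Euler equation}, preprint (2024).

\bibitem{CZEW} M. Coti Zelati, T. M. Elgindi and K. Widmayer, \emph{Enhanced dissipation in the Navier--Stokes equations near the Poiseuille flow}, Comm. Math. Phys. \textbf{378} (2020).

\bibitem{CZEW2} M. Coti Zelati, T. M. Elgindi and K. Widmayer, \emph{Stationary structures near the Kolmogorov and Poiseuille flows in the 2d Euler equations}, Arch. Ration. Mech. Anal. \textbf{247} (2023).

\bibitem{CF} N. Crouseilles and E. Faou, \emph{Quasi-periodic solutions of the 2D Euler equation}, Asymptot. Anal. \textbf{81} (2013).

\bibitem{Denisov} S. A. Denisov, \emph{Infinite superlinear growth of the gradient for the two-dimensional Euler equation}, Discrete Contin. Dyn. Syst. \textbf{23} (2009).

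\bibitem{DE} T. D. Drivas and T. M. Elgindi, \emph{Singularity formation in the incompressible Euler equation in finite and infinite time}, EMS Surv. Math. Sci. \textbf{10} (2023).

\bibitem{DEJ} T. D. Drivas, T. M. Elgindi and I.-J. Jeong, \emph{Twisting in Hamiltonian flows and perfect fluids}, Invent. Math. \textbf{238} (2024).

\bibitem{Fathi} A. Fathi, \emph{Transformations et hom\'eomorphismes pr\'eservant la mesure. Syst\`emes dynamiques minimaux}, Th\`ese, Orsay, 1980.

\bibitem{GG} J.-M. Gambaudo and \'E. Ghys, \emph{Enlacements asymptotiques}, Topology \textbf{36} (1997).

\bibitem{HN} F. Hamel and N. Nadirashvili, \emph{Shear flows of an ideal fluid and elliptic equations in unbounded domains}, Comm. Pure Appl. Math. \textbf{70} (2017).

\bibitem{IJ} A. D. Ionescu and H. Jia, \emph{Non-linear inviscid damping near monotonic shear flows}, Acta Math. \textbf{230} (2023).

\bibitem{KS} A. Kiselev and V. \v Sver\'ak, \emph{Small scale creation for solutions of the incompressible two-dimensional Euler equation}, Ann. of Math. \textbf{180} (2014).

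\bibitem{Koch} H. Koch, \emph{Transport and instability for perfect fluids}, Math. Ann. \textbf{323} (2002).

\bibitem{LZ} Z. Lin and C. Zeng, \emph{Inviscid dynamical structures near Couette flow}, Arch. Ration. Mech. Anal. \textbf{200} (2011).

\bibitem{MZ} N. Masmoudi and W. Zhao, \emph{Nonlinear inviscid damping for a class of monotone shear flows in a finite channel}, Ann. of Math. \textbf{199} (2024).

\bibitem{MS} M. E. McIntyre and T. G. Shepherd, \emph{An exact local conservation theorem for finite-amplitude disturbances to non-parallel shear flows, with remarks on Hamiltonian structure and on Arnol'd's stability theorems}, J. Fluid Mech. \textbf{181} (1987).

\bibitem{MSY} A. Morgulis, A. Shnirelman and V. Yudovich, \emph{Loss of smoothness and inherent instability of 2D inviscid fluid flows}, Comm. Partial Differential Equations \textbf{33} (2008).

\bibitem{Nadirashvili} N. S. Nadirashvili, \emph{Wandering solutions of the two-dimensional Euler equation}, Funct. Anal. Appl. \textbf{25} (1991).

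\bibitem{NZ} N. Nakamura and D. Zhu, \emph{Finite-amplitude wave activity and diffusive flux of potential vorticity in eddy--mean flow interaction}, J. Atmos. Sci. \textbf{67} (2010).

\bibitem{Sverak} V. \v Sver\'ak, \emph{Selected topics in fluid mechanics}, course notes, University of Minnesota, 2011--2012.

\bibitem{Yudovich} V. I. Yudovich, \emph{On the loss of smoothness of the solutions of the Euler equations and the inherent instability of flows of an ideal fluid}, Chaos \textbf{10} (2000).

\bibitem{Zhang} N. Zhang, \emph{Nonlinear stability of two-dimensional Poiseuille flow via a dilation multiplier}, arXiv:2611.28750 (2026).

\end{thebibliography}

\end{document}
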